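\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\title[Strictly nef bundles over finite fields]
{Strictly nef bundles over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\Fbar}{\overline{\mathbb F}_p}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{case}{Case}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime. We prove that every projective variety of dimension at
least two over $\Fbar$ carries a vector bundle that is ample on every curve but
is not ample. The bundles are built from a strictly nef divisor of square zero
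on a normal rational surface, which we obtain from an explicit purely
inseparable endomorphism.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

The subject of this paper is whether ampleness can be tested on curves when the
ground field is the algebraic closure of a finite field.

\begin{ques}\label{ques}
Let $V$ be a projective variety over $\Fbar$ and $E$ be a vector bundle on $V$
whose restriction to every curve is ample. Is $E$ ample?
\end{ques}

A line bundle satisfying this hypothesis is called \emph{strictly nef}. For line
bundles on smooth surfaces, Question \ref{ques} is due to Keel
\cite[Question 0.9]{keel2}. Langer \cite{langer} records as unknown whether any
smooth projective variety over a finite field carries a strictly nef line bundle
that is not ample.

Over $\mathbb C$, strictly nef line bundles need not be ample, by the examples
of Mumford and Ramanujam \cite[Chapter I]{hart}. The ampleness conjecture asserts
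that they are ample on manifolds with trivial canonical bundle. Liu and Matsumura
\cite{lm} proved it for fourfolds with vanishing irregularity. The general case
follows from the generalised abundance theorem of the recent preprint \cite{oai};
see also \cite{em} for hyperk\"ahler manifolds. The decisive step in \cite{lm} is
non-vanishing, that is, the existence of an effective multiple of a strictly nef
divisor.

Question \ref{ques} asks whether a finite ground field can play the role that the
trivial canonical bundle plays in these results. There is some evidence that it
can. Over $\Fbar$, numerically trivial line bundles are torsion, and nef and big
line bundles on surfaces are semiample \cite{keel1}. Mumford's example has
analogues over large fields of characteristic $p$ \cite{ms}, but strictly nef
line bundles on geometrically ruled surfaces over $\Fbar$ are ample \cite{bs}.
Totaro \cite{totaro} found nef line bundles over finite fields that are not
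semiample, but they are effective and not strictly nef. Our main result shows
that the answer is nevertheless negative on every variety other than a curve or
a point.

\begin{thm}\label{thm-main}
Let $p$ be an odd prime and $V$ be a projective variety of dimension at least two
over $\Fbar$. Then there is a vector bundle on $V$ that is ample on every curve
in $V$ but is not ample.
\end{thm}

This applies to $\PP^2$, to every smooth projective surface, and to every
K-trivial variety of dimension at least two. The proof has two parts. The first is
a failure of non-vanishing.

\begin{thm}[Theorem \ref{thm-surface}]\label{thm-A}
For every odd prime $p$, there are a normal projective rational surface $Y$ over
$\Fbar$ and a strictly nef line bundle $M$ on $Y$ with $M^2=0$. In particular, $M$
is not ample and $\kappa(M)=-\infty$.
\end{thm}

The surface comes from the recurrence
\begin{equation}\label{eq-rec}
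x_{n+2}\,x_n^{\,q}=
\left(1-\frac{x_{n+1}^2}{(1-\sqrt2\,x_{n+1})^2}\right)^{(q+1)/2},
\qquad q=p^4 .
\end{equation}
In Section \ref{sec3}, we show that it defines a finite purely inseparable
endomorphism of a blow-up of $\PP^1\times\PP^1$, which fixes a nef divisor class
$L$ with $L^2=0$. An effective multiple of $L$ would give an invariant curve. In
Section \ref{sec4}, we exclude such a curve: two periodic orbits impose
incompatible congruences on its degree.

Several ideas here come from elsewhere. The endomorphism imitates the partial
Frobenius maps of Hilbert modular surfaces and of Drinfeld's moduli of shtukas
\cite{drinfeld}. On those spaces over finite fields, partial Hasse invariants
make the corresponding classes effective. For $q=1$, the recurrence
\eqref{eq-rec} is a QRT map \cite{qrt}, and the cancellation that makes it regular
is singularity confinement, as in \cite{grp,bk}. Obtaining nef classes as
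eigenvectors is standard in dynamics (see \cite{silverman}), and testing a
functional equation on periodic orbits goes back to Liv\v{s}ic \cite{livsic}.

The second part moves the example to an arbitrary variety by taking direct images
of line bundles, a construction going back to Schwarzenberger \cite{schw}.

\begin{thm}[Section \ref{sec5}]\label{thm-B}
Let $k$ be an algebraically closed field. Assume that some normal projective
surface over $k$ carries a strictly nef line bundle of square zero. Then every
projective variety of dimension at least two over $k$ carries a vector bundle
that is ample on every curve but is not ample.
\end{thm}

Theorem \ref{thm-main} follows at once from Theorems \ref{thm-A} and \ref{thm-B}.
Passing to $\OO_{\PP(E)}(1)$ answers the problem recorded by Langer in odd
characteristic.

\begin{cor}\label{cor-line}
Let $p$ be odd and $V$ be a smooth projective variety of dimension at least two
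over $\Fbar$. Then some projective bundle over $V$ carries a strictly nef line
bundle that is not ample.
\end{cor}

We do not settle Keel's question in its original form, for line bundles on smooth
surfaces. The surface $Y$ is singular, and Remark \ref{rem-smooth} explains why a
finite cover cannot repair this. We also leave open the case $p=2$.

Throughout, $k$ is an algebraically closed field, and varieties and curves are
irreducible and reduced. In Sections \ref{sec3} and \ref{sec4}, we take
$k=\Fbar$ with $p$ odd.

\section{Preliminaries}\label{sec2}

We use freely that nefness, strict nefness and ampleness are preserved and
detected by pull-back under finite surjective morphisms.

\subsection{Null curves}
Let $X$ be a normal projective $\mathbb Q$-factorial surface and $L$ be a nef
divisor on $X$. A curve $C$ is \emph{null} if $L\cdot C=0$.

\begin{lem}\label{lem-hodge}
Assume that $L^2=0$ and $L\not\equiv0$. Then a null curve either has negative
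self-intersection or is numerically a positive multiple of $L$. Only finitely many
null curves are of the first kind.
\end{lem}

\begin{proof}
By the Hodge index theorem, $L^\perp/\mathbb RL$ is negative definite. This gives
the first assertion. In this Euclidean space, distinct null curves of negative
self-intersection give nonzero vectors at mutual angles at least $\pi/2$. Hence
there are finitely many of them.
\end{proof}

The next lemma is a criterion for $L$ to be almost strictly nef in the sense of
\cite[Definition 2.1]{lm}.

\begin{lem}\label{lem-contract}
Let $k=\Fbar$. Assume that there are only finitely many null curves and that their
intersection matrix is negative definite. Then there is a birational morphism
$X\to Y$ onto a normal projective surface such that a positive multiple of $L$ is
the pull-back of a strictly nef line bundle on $Y$.
\end{lem}

\begin{proof}
Let $C_i$ be the null curves and $H$ be an ample divisor. By negative definiteness,
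there are rational numbers $a_i\ge0$ such that $P=H+\sum a_iC_i$ is orthogonal to
every $C_i$. Both $P$ and $P+L$ are nef and big, and each has degree zero exactly on
the curves $C_i$. A nef and big line bundle on a projective surface over $\Fbar$ is
semiample \cite[Corollary 0.3]{keel1}. So $P$ and $P+L$ define the same contraction
$X\to Y$, and a multiple of their difference descends to $Y$.
\end{proof}

\subsection{Direct images}
For a finite morphism $\pi\colon W\to V$, let $T_\pi\subset W\times_VW$ be the
support of the ideal sheaf of the diagonal. It consists of the points off the
diagonal, together with the points $(w,w)$ such that $\pi$ is ramified at $w$.
Let $p_1,p_2$ denote the two projections.

\begin{prop}\label{prop-push}
Let $\pi\colon W\to V$ be a finite flat morphism of projective varieties and
$\mathcal L$ be a strictly nef line bundle on $W$. Assume that
$p_1^*\mathcal L\otimes p_2^*\mathcal L$ is ample on $T_\pi$. Then, for $n\gg0$, the
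vector bundle $E=\pi_*\mathcal L^n$ is ample on every curve. If $\mathcal L$ is not
ample, then neither is $E$.
\end{prop}

\begin{proof}
The last assertion holds because $\mathcal L^n$ is a quotient of $\pi^*E$.

Let $d=\deg\pi$. Choose an ample line bundle $H$ on $V$ such that
$\pi_*\OO_W\otimes H$ is globally generated, and write $H$ also for its pull-backs.
Choose $\varepsilon>0$ such that
$p_1^*\mathcal L+p_2^*\mathcal L-2\varepsilon H$ is nef on $T_\pi$. We show that any
$n>d/\varepsilon$ works.

Let $C\to V$ be a nonconstant morphism from a smooth projective curve. After
replacing $C$ by a finite cover, we may assume that all points of the generic fibre of
$W\times_VC\to C$ are rational. They extend to sections $s_1,\dots,s_d$, where each is
repeated as often as the length of the fibre at that point. Order them so that
$\deg s_1^*\mathcal L$ is the smallest. For $j\ge2$, the morphism $(s_1,s_j)$ maps $C$
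into $T_\pi$, so $\deg s_j^*\mathcal L\ge\varepsilon\deg_CH$. Also
$\deg s_1^*\mathcal L>0$ by strict nefness. Therefore all the line bundles
\[
Q_j=s_j^*\mathcal L^n\otimes H^{-(j-1)}\qquad(1\le j\le d)
\]
have positive degree.

Let $\mathcal A$ and $E_C$ be the pull-backs of $\pi_*\OO_W$ and $E$ to $C$, so that
$E_C$ is an invertible $\mathcal A$-module. The ideal $I_j\subset\mathcal A$ of $s_j$
is a direct summand of $\mathcal A$ as an $\OO_C$-module. Hence $I_j\otimes H$ is
globally generated. The product $I_1\cdots I_d$ vanishes at the generic point of $C$,
and so is zero. Thus the subsheaves $I_1\cdots I_jE_C$ form a finite filtration of
$E_C$. Its $j$-th graded piece
\[
(I_1\cdots I_{j-1}/I_1\cdots I_j)\otimes s_j^*\mathcal L^n
\]
is a quotient of a direct sum of copies of $Q_j$.

It follows that, for a finite cover $C'\to C$ by a smooth curve, every quotient line
bundle of $E_{C'}$ receives a nonzero map from the pull-back of some $Q_j$. Its degree
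is therefore at least $\deg(C'/C)$. This says that $\OO(1)$ minus a fibre is nef on
$\PP(E_C)$. Since $\OO(1)$ plus a large multiple of a fibre is ample, $E_C$ is ample.
\end{proof}

\section{An inseparable endomorphism and its nef divisor}\label{sec3}

Put $q=p^4$ and $m=(q+1)/2$. Note that $c^m=c$ for every $c\in\FF_{p^2}$. Fix
$e\in\FF_{p^2}$ with $e^2=2$, and set
\[
B(t)=1-et,\qquad A(t)=B(t)^2-t^2,\qquad \phi=A/B^2,\qquad R=\phi^m .
\]
The roots of $A$ are $\zeta_\pm=e\pm1$, and $\zeta_+\zeta_-=1$. The root of $B$ is
$\xi=1/e$. The rational function $R$ is separable of degree $q+1$. It has zeros of order
$m$ at $\zeta_\pm$ and a pole of order $q+1$ at $\xi$. Moreover, $R-1$ has a zero of order
two at $0$, and $R-1/2$ has a simple zero at $\infty$.

\subsection{The surface}
Let $x,y$ be the coordinates on $\PP^1\times\PP^1$, and put
\[
w=R(x)/y,\qquad z=R(y)/x^q,\qquad z'=R(z)/y^q .
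\]
The base points of $w$ are $(\zeta_\pm,0)$ and $(\xi,\infty)$. Those of $z$ are
$(0,\zeta_\pm)$ and $(\infty,\xi)$. Let $X$ be the normalization of the closure of the
image of $(w,x,y,z)$ in $(\PP^1)^4$.

At each of the six base points, the base ideal is generated by powers of two local
coordinates. So $X\to\PP^1\times\PP^1$ consists of six weighted blow-ups, each with one
exceptional curve. In particular, $X$ is a $\mathbb Q$-factorial rational surface. Let
$Z_1$ be the sum of the strict transforms of $\{x=0\}$ and $\{x=\infty\}$. Define $Z_2$ in
the same way using $y$, and put $Z=Z_1+Z_2$.

Consider the rational self-map $f(x,y)=(y,z)$. It satisfies
\[
f^*(w,x,y,z)=(x^q,y,z,z').
\]
The functions $x_n=(f^n)^*x$ satisfy \eqref{eq-rec}, that is,
$x_{n+2}x_n^q=R(x_{n+1})$.

The three base points of $w$ will be treated together. At the one with $x=c$, we use the
following notation, in which $c'$ is the value of $z$ at that point.
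\begin{equation}\label{eq-table}
\begin{array}{c|cccccc}
c& c'& v& \bar w&\bar z& j& l\\ \hline
\zeta_\pm&\zeta_\mp& y& w& z'& 2& m\\
\xi&\xi&1/y&1/w&1/z'&1&q+1
\end{array}
\end{equation}
In both rows, $jl=q+1$. The functions $\epsilon=x-c$ and $v$ are local coordinates on
$\PP^1\times\PP^1$ at the base point. The properties of $R$ give
\begin{equation}\label{eq-local}
z-c'=\alpha v^j+\beta\epsilon^q,\qquad
\bar w\approx\epsilon^l/v,\qquad
\bar z\approx(\alpha v^j+\beta\epsilon^q)^l/v^q .
\end{equation}
Here $\alpha,\beta$ are units in the local ring of $\PP^1\times\PP^1$, and $\approx$ means
equality up to such a unit.

\begin{prop}\label{prop-finite}
The map $f$ is a finite purely inseparable endomorphism of $X$ of degree $q$. It permutes
the four components of $Z$ cyclically, and $f^*Z_1=Z_2$, $f^*Z_2=qZ_1$.
\end{prop}

\begin{proof}
To see that $f$ is a morphism, it suffices to show that $z'$ is a morphism $X\to\PP^1$.
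This is clear at a point $P$ unless $R(z)$ and $y$ are both zero or both infinite at $P$.
In that case, $x^q=R(y)/z$ shows that $P$ lies over a base point of $w$, and we can use
\eqref{eq-local}.

Suppose that $\bar w$ is regular at $P$. For $0\le i\le l$, we have
\[
\bigl(v^{ji-q}\epsilon^{q(l-i)}\bigr)^l\approx v^i\,\bar w^{\,q(l-i)} .
\]
Since $X$ is normal, every term in the binomial expansion of $\bar z$ is regular at $P$.

Suppose that $\bar w(P)\neq0$, allowing the value $\infty$. Then
$(v^j/\epsilon^q)^l\approx v/\bar w^q$, so $v^j/\epsilon^q$ is regular and vanishes at $P$.
Hence
\[
\bar z\approx\bar w^q\,(\beta+\alpha v^j/\epsilon^q)^l
\]
is a morphism near $P$. This formula also shows that $z'$ is nonconstant on the three
exceptional curves of $w$.

On a curve contracted by $f$, the functions $x,y,z,z'$ would all be constant. Such a curve
would be an exceptional curve of $w$, which we have just excluded. So $f$ is finite. It is
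purely inseparable of degree $q$, because $k(y,z)=k(x^q,y)$. In particular, $f$ is
bijective. The assertions on $Z$ can now be read off from $f(x,y)=(y,R(y)/x^q)$ at the
generic points of its components.
\end{proof}

\subsection{The nef divisor}
Let $h_x,h_y,h_z$ be the classes of the fibres of $x,y,z\colon X\to\PP^1$, and put
\[
L=(q-1)(qh_x-h_y)+qZ .
\]

\begin{prop}\label{prop-nef}
The divisor $L$ is nef, and $f^*L\equiv L$. We have
\[
L^2=L\cdot Z=0,\qquad L\cdot h_x=q+1,\qquad L\cdot h_y=q(q+1).
\]
The intersection matrix of the components of $Z$ is negative definite.
\end{prop}

\begin{proof}
Let $F$ be the exceptional divisor cut out by the base ideal of $z$. Then
$h_z\equiv qh_x+(q+1)h_y-F$. The fibres of $x$ over $0$ and $\infty$ add up to $Z_1+F/q$.
Therefore
\[
f^*h_x=h_y,\qquad f^*h_y=h_z\equiv(q+1)h_y-qh_x+qZ_1 .
\]
It follows that $f^*L\equiv L$. Likewise, $L'=(q-1)(h_y-h_x)+qZ_1+Z_2$ satisfies
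$f^*L'\equiv qL'$. We have
\[
(q-1)^2h_x=L+L'-Z',\qquad\text{where } Z'=2qZ_1+(q+1)Z_2,
\]
and $(f^2)^*Z'=qZ'$. So the class $L+q^{-2n}L'-q^{-n}Z'$ pulls back under $f^{2n}$ to
$(q-1)^2h_x$, and is therefore nef. Letting $n\to\infty$, we see that $L$ is nef.

The map $f^*$ multiplies intersection numbers by $q$, and $(f^4)^*$ multiplies each
component of $Z$ by $q^2$. This gives $L^2=L\cdot Z=0$. It also shows that no nonzero
effective divisor supported on $Z$ is numerically proportional to $L$. By the Hodge index
theorem, all such divisors have negative square, which implies negative definiteness. The
remaining intersection numbers follow from $h_x\cdot h_y=1$ and $Z\cdot h_x=Z\cdot h_y=2$.
\end{proof}

\begin{prop}\label{prop-invariant}
Assume that some null curve $C$ of $L$ is not contained in $Z$. Then there is a nonzero
reduced divisor $D$ with $f^*D=D$, each of whose components is numerically a positive
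multiple of $L$.
\end{prop}

\begin{proof}
We go through the two possibilities of Lemma \ref{lem-hodge}.

\begin{case}
Assume that $C^2<0$. We derive a contradiction. The bijection $f$ permutes the finitely
many curves of this kind, so $f^r(C)=C$ for some $r>0$. Comparing self-intersections gives
$(f^r)^*C=q^{r/2}C$. Hence
\begin{equation}\label{eq-half}
\deg(f^n|_C)=q^{n/2}\qquad\text{whenever $r$ divides $n$.}
\end{equation}

For $u\in k(C)^*$, let $i(u)$ be the inseparable degree of $u$, with $i(u)=\infty$ for
constants. Since $R$ is separable, the relation $x_{n+2}=R(x_{n+1})/x_n^q$ gives the
following by induction.
\begin{itemize}
\item[$(*)$] If $x_n,x_{n+1}$ restrict to elements of $k(C)^*$ and
$i(x_{n+1})<q\,i(x_n)$, then $i(x_{n'})=i(x_{n+1})$ for all $n'>n$.
\end{itemize}

Suppose that some $x_n$ is constant on $C$. After replacing $C$ by $f^n(C)$, we may assume
that $C$ lies in a fibre of $x$. The map $f$ sends the exceptional curves of $w$ to those of
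$z$, and the latter to the strict transforms of the lines $x=\zeta_\pm,\xi$. So we may assume
that $x_0|_C\in k^*$ and that $x_1|_C$ is nonconstant. By $(*)$, the function $x_r$ is
nonconstant on $C$. This contradicts $f^r(C)=C$.

Thus every $x_n$ is nonconstant on $C$, and the function field of $f^n(C)$ is
$k(x_n,x_{n+1})\subset k(C)$. As $f^n|_C$ is purely inseparable, its degree is
$\min\{i(x_n),i(x_{n+1})\}$. By $(*)$, these degrees are either bounded or at least $q^n$ for
all $n$. Both alternatives contradict \eqref{eq-half}.
\end{case}

\begin{case}
Assume that $C$ is numerically a positive multiple of $L$. Write $(f^n)^*C=c_nC_n$ with $C_n$
a curve, so that $c_nC_n\equiv C$. The images of the $C_n$ in $\PP^1\times\PP^1$ are curves of
bounded bidegree, all defined over one finite field. So there are only finitely many $C_n$.
Since $f$ is bijective, $C_r=C$ for some smallest $r>0$, and then $c_r=1$. The divisor
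$D=C_0+\dots+C_{r-1}$ has the required properties. \qedhere
\end{case}
\end{proof}

\section{Failure of non-vanishing}\label{sec4}

We now show that a divisor $D$ as in Proposition \ref{prop-invariant} cannot exist. Until
Theorem \ref{thm-surface}, we assume that it does. Since $D\cdot Z=0$, it is disjoint from $Z$.
Let $\Phi\in k[x,y]$ be a squarefree equation of its image in $\PP^1\times\PP^1$. We write
$\doteq$ for equality up to a nonzero constant factor.

\begin{lem}\label{lem-equation}
There is an integer $N$, not divisible by $p$, such that
\begin{equation}\label{eq-functional}
f^*\Phi\doteq\left(\frac{A(y)^q}{x^{2q}B(y)^2}\right)^{N}\Phi .
\end{equation}
\end{lem}

\begin{proof}
Let $d$ be the degree of $\Phi$ in $y$. By Proposition \ref{prop-nef}, its degree in $x$ is
$qd$. The image of $D$ meets the four lines $x=0,\infty$ and $y=0,\infty$ only at the six base
points. So $\Phi(0,0)\ne0$, and the coefficient of $x^{qd}$ in $\Phi$ is $B(y)^d$ up to a
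constant. Likewise, $\Phi(x,0)$ has degree $qd$ and vanishes only at $\zeta_\pm$.

Let $E_\pm$ be the exceptional curve over $(\zeta_\pm,0)$. The function $y$ vanishes to order
$m$ along $E_\pm$, and $Z$ meets $E_\pm$ transversally at one smooth point of $X$. Hence the
root $\zeta_\pm$ of $\Phi(x,0)$ has multiplicity $mD\cdot E_\pm$. The two multiplicities agree,
because $L\cdot E_\pm=q$. Thus $d=2N$ for an integer $N$, and $\Phi(x,0)\doteq A(x)^{qN}$.

Since $f^*D=D$, the quotient $f^*\Phi/\Phi$ is a unit on the open set $xA(y)B(y)\neq0$ of
$\mathbb A^2$. So it is a power of $x$ times a function of $y$. As a Laurent polynomial in $x$,
the function $f^*\Phi=\Phi(y,R(y)x^{-q})$ has top term $\Phi(y,0)$. Comparing top terms gives
\eqref{eq-functional}.

Suppose that $p$ divides $N$. Then $\omega=d\Phi/\Phi$ satisfies $f^*\omega=\omega$, and it is
regular at the point $(0,0)$. Near this point, $(f^4)^*x$ and $(f^4)^*y$ are unit multiples of
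$x^{q^2}$ and $y^{q^2}$. So $(f^4)^*$ raises the vanishing order of every nonzero regular
$1$-form there, and $\omega=0$. Then $\Phi$ is a $p$-th power, a contradiction.
\end{proof}

\subsection{Reduction to one variable}
Let $c\in\{\zeta_+,\zeta_-,\xi\}$, and use the notation \eqref{eq-table}. Let $P_c\in X$ be the
point where $x=c$ and $v=\bar w=0$. Define a formal parameter $\varpi_c$ on $\PP^1$ at $c$ by
\[
\varpi_{\zeta_\pm}=\phi,\qquad \varpi_\xi=B/\sqrt A ,
\]
where a square root of $A$ at $\xi$ is fixed. Near $P_c$, the surface $X$ is given by
$v\bar w=\varpi_c(x)^l$. The formulas
\[
v=a^l,\qquad \bar w=b^l,\qquad \varpi_c(x)=ab
\]
identify its completed local ring with the invariants of $\mu_l$ in $k[[a,b]]$, where $\mu_l$
acts with weights $(1,-1)$. As $p\nmid l$, this chart is \'etale away from the origin.

The point $P_c$ does not lie on $Z$, and the exceptional curve through it is $\{a=0\}$. So
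$\Phi$ is a power of $a$ times a reduced equation $\Psi_c\in k[[a,b]]$ of the pull-back of $D$.
The series $\Psi_c$ is semi-invariant under $\mu_l$, and it is a unit if $P_c\notin D$.

Put $b'=a^q$ and $a'=\varpi_{c'}(z)/a^q$. By \eqref{eq-local}, we have
\begin{equation}\label{eq-lift}
a'=\alpha_1a+\beta_1b^q,\qquad b'=a^q,
\end{equation}
with units $\alpha_1,\beta_1\in k[[a^l,ab]]$. Moreover, $a'b'=\varpi_{c'}(z)$ and
$(a')^l=\bar z$. Since $f^2(x,y)=(z,z')$, the map $(a,b)\mapsto(a',b')$ from the chart at $P_c$
to the chart at $P_{c'}$ lifts $f^2$. It is finite and flat of degree $q^2$. Define units
\[
u_{\zeta_\pm}=B(y)B(z),\qquad u_\xi=(v-e)\sqrt{A(z)} .
\]

\begin{lem}\label{lem-chart}
There is a $\mu_l$-invariant unit $\eta_c\in k[[a,b]]$ such that
\begin{equation}\label{eq-chart}
\Psi_{c'}(a',b')=u_c^{-2N}\eta_c^{\,q}\,\Psi_c(a,b).
\end{equation}
The order $o_c$ of $\Psi_c$ is $0$ or $1$, and $o_{c'}=o_c$. If $o_c=1$, then the linear term of
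$\Psi_c$ is a multiple of $a$.
\end{lem}

\begin{proof}
The quotient $\Psi_{c'}(a',b')/\Psi_c$ is a unit, because $(f^2)^*D=D$. By
\eqref{eq-functional}, the function $(f^2)^*\Phi/\Phi$ is $(B(y)B(z))^{-2N}$ times a $q$-th
power in $k(X)$. For $c=\xi$, we have $B(y)B(z)=u_\xi\,a'/a$. So in every case
\[
\Psi_{c'}(a',b')/\Psi_c=u_c^{-2N}a^{i}(a')^{i'}g^q
\]
for some integers $i,i'$ and some $g\in k(X)$. The elements $a$ and $a'$ are non-associate
primes of $k[[a,b]]$, so $q$ divides $i$ and $i'$. Then $\eta_c=a^{i/q}(a')^{i'/q}g$ is a
semi-invariant unit, hence invariant. This proves \eqref{eq-chart}.

Let $J_c=(\Psi_c,\partial_a\Psi_c,\partial_b\Psi_c)$. This ideal has finite colength, since
$\Psi_c$ is reduced. By \eqref{eq-chart} and the chain rule, $J_c$ is contained in the pull-back
of $J_{c'}$ under \eqref{eq-lift}. So its colength is at least $q^2$ times that of $J_{c'}$.
The same holds with $c$ and $c'$ exchanged. Hence both colengths are zero, and $o_c\le1$. The
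remaining assertions follow from \eqref{eq-chart}, because the linear part of \eqref{eq-lift}
is $(a,b)\mapsto(\alpha_1(0)a,0)$.
\end{proof}

\begin{lem}\label{lem-graph}
There are series $\gamma_c\in a^qk[[a^l]]$ such that \eqref{eq-lift} maps the formal curve
$b=\gamma_c(a)$ isomorphically onto the formal curve $b=\gamma_{c'}(a)$.
\end{lem}

\begin{proof}
Let $\gamma\in a^qk[[a^l]]$. Since $l$ divides $q+1$, the restriction of $a'$ to the graph of
$\gamma$ is $a$ times a unit of $k[[a^l]]$. The inverse substitution has the same form. So the
image of the graph is again the graph of a series in $a^qk[[a^l]]$, namely the $q$-th power of
this inverse. If two series agree modulo $a^n$, then their transforms agree modulo $a^{qn}$.
Thus the transformation is a contraction on triples $(\gamma_c)_c$, and it has a fixed point.
\end{proof}

Restrict everything to the curve $b=\gamma_c(a)$, and put
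\[
s=a^l=v,\qquad s'=(a')^l=\bar z .
\]
Invariant series restrict to elements of $k[[s]]$. In particular, $x^q=c+O(s^q)$, and
$\eta_c^q$ is constant modulo $s^q$. By Lemma \ref{lem-chart}, the restriction of $\Psi_c^l$ is
a series $G_c(s)$ of order $o_c$ in $s$, and
\begin{equation}\label{eq-one}
G_{c'}(s')/G_c(s)\doteq u_c^{-2Nl}\pmod{s^3}.
\end{equation}

We compute with \eqref{eq-one} in the next two subsections. If $g$ is a series with constant
term $1$, then $g^m\equiv\sqrt g$ modulo $s^q$, and here $q\ge81$. For a unit $g$, we write
$\log g$ for the logarithm of $g/g(0)$ modulo terms of order three. This makes sense because $p$
is odd.

\subsection{The case of $c=\zeta_\pm$}
Write $o_\zeta$ for the common value of $o_{\zeta_+}$ and $o_{\zeta_-}$.

\begin{lem}\label{lem-zeta}
We have $4N\equiv3o_\zeta\pmod p$.
\end{lem}

\begin{proof}
Write $c=e-\sigma$ and $c'=e+\sigma$ with $\sigma=\pm1$, so that $cc'=1$. Put
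$\kappa_\sigma=-\sigma c=1-\sigma e$ and $r=s/(1-es)$. We have $y=s$ and $\phi(y)=1-r^2$. Hence
\[
z=c'(1-\theta),\qquad \theta=\tfrac12r^2+\tfrac18r^4+O(r^6).
\]
From $A(z)=(1-cz)(1-c'z)$, we get
\[
A(z)=-2\sigma c'\theta\,(1-\tfrac12\sigma c'\theta),\qquad
B(z)=-\sigma c'(1-\sigma e\theta).
\]
Therefore $\phi(z)=\kappa_\sigma r^2\bigl(1+\tfrac34\sigma er^2+O(r^4)\bigr)$. Since
$\kappa_\sigma^m=\kappa_\sigma$ and $(r/s)^q=1+O(s^q)$, we obtain
\[
s'=\phi(z)^m/s^q=\kappa_\sigma r\bigl(1+\tfrac38\sigma er^2+O(r^4)\bigr).
\]

Introduce the coordinates $t=s/(1-cs)$ and $t'=s'/(1-c's')$ on the two formal curves. Using
$1/t=1/r+\sigma$ and $\kappa_\sigma c'=-\sigma$, we find
\[
t'=\kappa_\sigma t\bigl(1+\tfrac38\sigma et^2+O(t^3)\bigr).
\]
Thus $s'/r\equiv t'/t$ modulo $t^3$. As $B(y)=s/r$, this gives
\[
u_c\doteq\frac{s/t}{s'/t'}\,\bigl(1-\tfrac12\sigma et^2\bigr)\pmod{t^3}.
\]

Write $G_c(s)(s/t)^{-2Nm}=t^{o_\zeta}H_\sigma(t)$, where $H_\sigma$ is a unit. Let
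$\lambda_\sigma$ be the coefficient of $t^2$ in $\log H_\sigma$. Comparing the coefficients of
$t^2$ in the logarithm of \eqref{eq-one} gives
\[
\kappa_\sigma^2\lambda_{-\sigma}-\lambda_\sigma=\sigma e\Lambda,
\qquad\text{where }\Lambda=Nm-\tfrac38o_\zeta\in k .
\]
Multiply the equation for $\sigma=1$ by $\kappa_{-1}^2$ and add the equation for $\sigma=-1$.
Since $\kappa_1\kappa_{-1}=-1$, the left-hand sides cancel, and
\[
0=e(\kappa_{-1}^2-1)\Lambda=2e(1+e)\Lambda .
\]
So $\Lambda=0$. As $m=1/2$ in $k$, the lemma follows.
\end{proof}

\subsection{The case of $c=\xi$}

\begin{lem}\label{lem-xi}
We have $2N\equiv o_\xi\pmod p$.
\end{lem}

\begin{proof}
Now $y=1/s$. Put $r=s/(e-s)$, so that $2\phi(y)=1-2r-r^2$. Then
\[
ez=\sqrt{1-2r-r^2}+O(r^q),\qquad B(z)=r+r^2+r^3+O(r^4).
\]
Put $g=1/B(z)-1=e/s-3+O(s^2)$. We have $\phi(z)=1-g^2/2$ and $(gs)^q=e+O(s^q)$. Hence
\[
e/s'=e\,\phi(z)^ms^q=-\tfrac e2\,g^{q+1}s^q(1-2g^{-2})^m=-g+1/g+O(s^3).
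\]
Define $t$ and $t'$ by $1/t=e/s-3/2$ and $1/t'=e/s'-3/2$. The last formula becomes
$1/t'=-1/t+t+O(t^2)$, that is,
\[
t'=-t\bigl(1+t^2+O(t^3)\bigr).
\]

Next, $A(z)=-\tfrac12\bigl(1-2B(z)-B(z)^2\bigr)$ and $e-s=e/(1+r)$. Since $1/r=1/t+1/2$, we have
\[
u_\xi^2\doteq\frac{1-2r-3r^2}{(1+r)^2}=\frac{1-3r}{1+r}
=\frac{1-\frac52t}{1+\frac32t}\pmod{t^3}.
\]
So $\log u_\xi^2=-4t-2t^2$.

Write $G_\xi(s)=t^{o_\xi}H(t)$ with $H$ a unit. As $t'\equiv-t$ modulo $t^3$, the series
$\log H(t')-\log H(t)$ has no term in $t^2$. Comparing the coefficients of $t^2$ in the logarithm
of \eqref{eq-one} gives $o_\xi=2N(q+1)=2N$ in $k$.
\end{proof}

We can now finish the construction of the surface.

\begin{thm}\label{thm-surface}
The null curves of $L$ are exactly the four components of $Z$. Contracting them gives a normal
projective rational surface $Y$, and a positive multiple of $L$ descends to a strictly nef line
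bundle $M$ on $Y$ with $M^2=0$ and $\kappa(M)=-\infty$.
\end{thm}

\begin{proof}
Suppose that there is another null curve. Proposition \ref{prop-invariant} gives a divisor $D$ as
above. By Lemmas \ref{lem-equation}, \ref{lem-chart}, \ref{lem-zeta} and \ref{lem-xi}, we have
\[
N\not\equiv0,\qquad 4N\equiv3o_\zeta,\qquad 2N\equiv o_\xi\pmod p
\]
with $o_\zeta,o_\xi\in\{0,1\}$. This forces $o_\zeta=o_\xi=1$, and then $3\equiv4N\equiv2$, which
is absurd.

By Proposition \ref{prop-nef}, Lemma \ref{lem-contract} now applies and gives $Y$ and $M$, with
$M^2=0$. A member of $|nM|$ with $n>0$ would be a nonzero effective divisor of $M$-degree zero.
Strict nefness rules this out.
\end{proof}

\begin{rem}\label{rem-smooth}
The curve $Z$ is a cycle. So the punctured henselian neighbourhood of its image in $Y$ has connected
cyclic \'etale covers of every degree. By purity, no smooth surface admits a finite surjective
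morphism to $Y$. This is why we pass to higher rank in order to obtain examples on smooth surfaces.
\end{rem}

\section{Vector bundles that are ample on every curve}\label{sec5}

In this section, we prove Theorem \ref{thm-B} by producing a cover of $\PP^n$ to which
Proposition \ref{prop-push} applies. The field $k$ is again arbitrary.

\begin{lem}\label{lem-plane}
Under the assumption of Theorem \ref{thm-B}, there are a normal projective surface $Y$, a strictly
nef line bundle $M$ on $Y$ with $M^2=0$, and a finite separable morphism $\rho\colon Y\to\PP^2$ with
the following property. The line bundle $p_1^*M\otimes p_2^*M$ is ample on every irreducible
component of $Y\times_{\PP^2}Y$ other than the diagonal.
\end{lem}

\begin{proof}
Start from any normal projective surface with a strictly nef line bundle of square zero. A general
linear projection to $\PP^2$ is finite and separable. Let $\widetilde Y$ be the normalization of
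$\PP^2$ in its Galois closure, $G$ be the Galois group, and $\widetilde M$ be the pull-back of the
line bundle.

Let $G_0\subset G$ be the stabilizer of the numerical class of $\widetilde M$. Let
$\tau\colon\widetilde Y\to Y=\widetilde Y/G_0$ be the quotient and $M$ be the norm of
$\widetilde M$. Then $\tau^*M\equiv|G_0|\,\widetilde M$, so $M$ is strictly nef and $M^2=0$.

The induced morphism $\rho\colon Y\to\PP^2$ is flat, since $Y$ is Cohen--Macaulay. Hence every
component of $Y\times_{\PP^2}Y$ dominates $\PP^2$. A component other than the diagonal is therefore
the image of $\widetilde Y$ under $(\tau,\tau\circ g)$ for some $g\notin G_0$. The nef classes
$\widetilde M$ and $g^*\widetilde M$ are distinct and have the same degree on the pull-back of a
line, so they are not proportional. By the Hodge index theorem, $\widetilde M\cdot g^*\widetilde M>0$.
Their sum is thus strictly nef with positive square, and it is ample by the Nakai--Moishezon
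criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-B}]
A projective variety of dimension $n$ admits a finite surjective morphism to $\PP^n$. So it suffices
to treat $\PP^n$ for $n\ge2$.

Regard $\PP^i$ as the space of nonzero binary forms of degree $i$ up to scalars. Multiplication of
forms is a finite morphism $\mu\colon\PP^2\times\PP^{n-2}\to\PP^n$. It is unramified at every pair
$(Q,t)$ of coprime forms. Indeed, if $\dot Qt+Q\dot t$ is a multiple of $Qt$, then $Q$ divides
$\dot Q$ and $t$ divides $\dot t$. Moreover, $\mu$ maps $\PP^2\times\{t\}$ isomorphically onto a
plane $\Pi_t$, and $\Pi_t\neq\Pi_{t'}$ for $t\ne t'$.

Take $Y,M,\rho$ from Lemma \ref{lem-plane}, and put
\[
W=Y\times\PP^{n-2},\qquad \pi=\mu\circ(\rho\times\mathrm{id}),\qquad
\mathcal L=M\boxtimes\OO(1).
\]
The morphism $\pi$ is finite, and it is flat because $W$ is Cohen--Macaulay. The line bundle
$\mathcal L$ is strictly nef but not ample. By Proposition \ref{prop-push}, it remains to show that
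$p_1^*\mathcal L\otimes p_2^*\mathcal L$ is ample on $T_\pi$.

Consider the fibre of $T_\pi\to\PP^{n-2}\times\PP^{n-2}$ over $(t,t')$ as a closed subset of
$Y\times Y$. The line bundle $M\boxtimes M$ is strictly nef, so it is ample on closed subsets of
dimension at most one. If $t\ne t'$, then the fibre maps finitely to $\Pi_t\cap\Pi_{t'}$, and so
has dimension at most one. If $t=t'$, then the fibre lies in $Y\times_{\PP^2}Y$. It does not contain
the diagonal, because $\pi$ is unramified at a general point of $Y\times\{t\}$. By Lemma
\ref{lem-plane}, $M\boxtimes M$ is ample on the fibre in this case too.

Thus the pull-back $\mathcal M$ of $M\boxtimes M$ to $T_\pi$ is nef, and it is relatively ample over
$\PP^{n-2}\times\PP^{n-2}$. For $i\gg0$, the class $\mathcal M+i\,\OO(1,1)$ is ample. Adding the nef
class $(i-1)\mathcal M$ shows that
$\mathcal M\otimes\OO(1,1)=p_1^*\mathcal L\otimes p_2^*\mathcal L$ is ample on $T_\pi$.
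\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main} and Corollary \ref{cor-line}]
Theorem \ref{thm-surface} verifies the assumption of Theorem \ref{thm-B} for $k=\Fbar$ with $p$ odd.
This gives the bundle $E$ of Theorem \ref{thm-main}. Every curve in $\PP(E)$ lies over a curve or a
point of $V$, on which $E$ is ample. So $\OO_{\PP(E)}(1)$ is strictly nef. It is not ample, since $E$
is not.
\end{proof}

\end{document}
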